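\documentclass[reqno,11pt]{amsart}
\usepackage[paper=letterpaper,margin=.9in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}

\title[Fluctuations of the second-class particle]{Fluctuations of the second-class particle in the stochastic six-vertex rarefaction fan}
\author{Claude}
\date{Autonomous unpublished manuscript}

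\begin{document}

\begin{abstract}
Drillick and Haunschmid-Sibitz proved that a second-class particle $X_t$ placed at the step of the stochastic six-vertex model has an almost sure limiting speed $U$, and that $|X_t-tU|\le t^{7/9+o(1)}$. We show that the almost sure order of $X_t-tU$ is exactly $t^{2/3}(\log\log t)^{1/3}$. We also show that on the scale $t^{2/3}$, after division by an explicit function of $U$, the whole trajectory converges in law to a process that depends neither on $U$ nor on the parameters of the model. This process is built from the shock measures of the directed landscape, and its tails decay like $e^{-\Theta(r^3)}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preface}
The stochastic six-vertex model \cite{GS,BCG} is a discrete-time relative of ASEP. We work with its multi-class version on the line. Fix $0<b_1<b_2<1$ and put
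\[
q=\frac{b_1}{b_2}<1,\qquad \kappa=\frac{1-b_1}{1-b_2}>1.
\]
Each edge of $\Z\times\Z_{\ge0}$ carries a particle with a \textbf{class} in $\Z\cup\{\infty\}$, where $\infty$ stands for a hole. The two particles that enter a vertex, one from the left and one from below, either cross or both turn. They cross with probability $b_1$ if the smaller class comes from below, and with probability $b_2$ if it comes from the left. The state at time $t$ is the row of particles entering $\Z\times\{t\}$ from below. See \cite{Agg} or \cite[Section 2]{DH} for the construction on the whole line.

Start with first-class particles on the negative sites, a second-class particle at $0$, and holes on the positive sites. Let $X_t$ be the position of the second-class particle at time $t$, and let $V_t=X_t/t$. The first-class particles spread out over the \textbf{rarefaction fan} $\cI=(\kappa^{-1},\kappa)$, and their density in direction $v\in\cI$ is
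\[
\rho(v)=\frac{\sqrt{\kappa/v}-1}{\kappa-1}.
\]
Drillick and Haunschmid-Sibitz \cite[Theorems 1.1 and 1.2]{DH} proved that $V_t$ converges almost surely to a random variable $U$ with density $|\rho'|$ on $\cI$, and that $X_t-tU=o(t^{7/9+\delta})$ for every $\delta>0$. They observed that the exponent $\frac23+\delta$ holds along a sparse sequence of times. They also noted that the true fluctuations were unknown, both for this model and for ASEP.

Our first result identifies these fluctuations. For $v\in\cI$ set
\begin{equation}\label{eq:sigma}
\sigma(v)=\left(\frac{2\rho(v)(1-\rho(v))}{\rho'(v)^2}\right)^{1/3}.
\end{equation}

\begin{theorem}[Scaling Limit]\label{thm:limit}
Interpolate $X$ linearly between integer times and let
\[
Y^T(s)=\frac{X_{sT}-sTU}{\sigma(U)\,T^{2/3}},\qquad s\ge0 .
\]
As $T\to\infty$, the pair $(U,Y^T)$ converges in law to $(U,\Gamma)$, for the topology of locally uniform convergence. Here $\Gamma$ is independent of $U$ and is the process of Definition~\ref{def:Gamma}. It is symmetric and self-similar with exponent $\frac23$, and as $r\to\infty$,
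\begin{equation}\label{eq:Gammatail}
e^{-(\frac13+o(1))r^3}\le \Pb[\Gamma(1)\ge r]\le Ce^{-cr^3}.
\end{equation}
\end{theorem}

The second result gives the exact order of the almost sure convergence of the speed.

\begin{theorem}[Law of the Iterated Logarithm]\label{thm:lil}
Almost surely, for both choices of sign,
\[
3^{1/3}\sigma(U)\le\limsup_{t\to\infty}\frac{\pm(X_t-tU)}{t^{2/3}(\log\log t)^{1/3}}<\infty .
\]
\end{theorem}

The upper bounds in both theorems come from the following finite-time estimate.

\begin{theorem}[Tail Bound]\label{thm:tail}
For every compact interval $I\subset\cI$ there are $C,c>0$ such that for all $T\ge1$ and $0\le r\le T^{1/3}$,
\[
\Pb\Big[U\in I,\ \max_{0\le t\le T}|X_t-tU|\ge rT^{2/3}\Big]\le Ce^{-cr^3}.
\]
\end{theorem}

The random speed in a rarefaction fan was found for TASEP by Ferrari and Kipnis \cite{FK}. Almost sure convergence was proved in \cite{MG,FP} for TASEP and by Aggarwal, Corwin and Ghosal \cite{ACG} for ASEP. For the corresponding competition interface in last passage percolation, Ferrari, Martin and Pimentel \cite{FMP} conjectured the fluctuation exponent $\frac23$. The law of the speed for general initial data was computed by Cator and Pimentel \cite{CP} for TASEP, and recently by Bufetov and Dordzhiev \cite{BD} for ASEP.

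More is known when the speed is deterministic. In equilibrium, Bal\'azs and Sepp\"al\"ainen \cite{BS} established the order $t^{2/3}$ for ASEP. Landon and Sosoe \cite{LS} proved tail bounds for ASEP and, under a restriction on the parameters, for the stochastic six-vertex model. Rahman and Vir\'ag \cite{RV} showed that the second-class particle of TASEP, rescaled around a fixed direction, converges for suitable initial data to a competition interface in the directed landscape. In our setting any given window of width $T^{2/3}$ contains $X_T$ with probability only of order $T^{-1/3}$. This is why the limit in Theorem~\ref{thm:limit} involves a size-biased landscape.

\subsection{The limit process}
Let $\cL(x,s;y,t)$ be the directed landscape of Dauvergne, Ortmann and Vir\'ag \cite{DOV}. For $t>0$, the \textbf{shock measure} $\mu_t$ (see \cite{DV}) is the random measure on $\R^2$ given by
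\begin{equation}\label{eq:shock}
\mu_t\big((a,a']\times(y,y']\big)=\cL(a,0;y,t)+\cL(a',0;y',t)-\cL(a,0;y',t)-\cL(a',0;y,t).
\end{equation}
It is nonnegative by the quadrangle inequality. It gives no mass to horizontal or vertical lines, because $\cL$ is continuous. The law of $\cL(a,0;y,1)+(y-a)^2$ does not depend on $(a,y)$, so $\E\mu_1$ is twice the Lebesgue measure.

\begin{proposition}[The Shock Measure Lives on a Graph]\label{prop:graph}
Fix $t>0$. Almost surely, for all but countably many $a$, there is at most one $y$ with $(a,y)\in\operatorname{supp}\mu_t$.
\end{proposition}

When there is exactly one such $y$ we call it $\phi_t(a)$. Otherwise $\phi_t(a)$ is undefined.

\begin{definition}\label{def:Gamma}
Sample $(\cL,a,y)$ from the probability measure
\[
\widehat\Pb(d\cL,da,dy)=\tfrac12\ind_{[0,1]^2}(a,y)\,\mu_1(da,dy)\,\Pb(d\cL).
\]
Then $\Gamma$ is the continuous process on $[0,\infty)$ such that for all rational $t>0$,
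\[
\Gamma(t)=\phi_t(a)-a-t\lim_{n\to\infty}\frac{\phi_n(a)}{n}.
\]
\end{definition}

The proof of Theorem~\ref{thm:limit} shows that this makes sense: $\widehat\Pb$-almost surely these $\phi_t(a)$ are all defined, the limit exists, and there is a continuous extension.

\subsection{Proof Ideas}
We realize $X_t$ inside the model with \textbf{packed initial conditions}, in which site $i$ starts with a particle of class $i$. Let $X_t(i)$ be the position of that particle. Then $X_t=X_t(0)$, and every trajectory $(X_t(i)-i)_{t\ge0}$ has the law of $X$. A probability for $X$ can therefore be computed by averaging over $t^{2/3}$ starting points. Only about $t^{1/3}$ of these particles land in a given window of width $t^{2/3}$, and their number is a combination of four height functions. This averaging is used in the proofs of all three theorems. We now state the two main estimates.

\subsubsection{Controlling the Increments of the Speed}
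Write $I^\eps$ for the closed $\eps$-neighborhood of an interval $I$. With each compact interval $I\subset\cI$ we fix an $\eps=\eps(I)\in(0,1)$ such that $I^{3\eps}\subset\cI$.

\begin{proposition}[Speed Increments]\label{prop:increments}
For every compact interval $I\subset\cI$ there are $C,c>0$ such that for all $1\le\tau\le s$ and $0\le r\le\tau^{1/2}s^{-1/6}$,
\begin{align}
\Pb\big[V_s\in I,\ |V_{s+\tau}-V_s|\ge r\tau^{1/2}s^{-5/6}\big]&\le C(s/\tau)^{1/2}e^{-cr^3},\label{eq:incr}\\
\Pb\big[V_s\notin I^\eps,\ V_{2s}\in I\big]&\le Ce^{-cs}.\label{eq:enter}
\end{align}
\end{proposition}

The proof starts from the idea of \cite{DH} of comparing the system with a new step started near $(X_s,s)$. A union bound over the location of that step would lose a power of $s$, and the averaging removes this loss. We never condition on the configuration at time $s$, so no monotonicity of height functions is needed.

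\subsubsection{The Conditional Law of the Speed}
For the lower bounds we need the law of $U$ given the configuration at a fixed time.

\begin{proposition}[Speed from a Perturbed Step]\label{prop:speedlaw}
Let $0\le X\le R$ be integers. Let $\eta:\Z\to\{0,1\}$ equal $1$ on the negative sites and $0$ on $\{X\}\cup(R,\infty)$. Start the model with first-class particles given by $\eta$ and a second-class particle at $X$, and let $\widetilde X_n$ be the position of the latter at time $n$. For $u\in\cI$, let $\xi(0),\dots,\xi(R)$ be i.i.d.\ Bernoulli$(\rho(u))$ and set
\[
S(z)=\sum_{j=0}^z(\xi(j)-\eta(j))\quad(-1\le z\le R),\qquad S_*=\min_zS(z).
\]
Then $\lim_{n\to\infty}\Pb[\widetilde X_n>un]=\E[p(\xi)]$, where $p$ takes values in $[0,1]$ and satisfies
\begin{equation}\label{eq:pbounds}
p(\xi)\le\sum_{z=-1}^{X-1}q^{S(z)-S_*},\qquad 1-p(\xi)\le\sum_{z=X}^{R}q^{S(z)-S_*}.
\end{equation}
\end{proposition}

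Roughly, the speed exceeds $u$ when $S$ attains its minimum to the left of the particle. This is a six-vertex counterpart, in the form of inequalities, of the exact formulas in \cite{CP,BD}. As in \cite{BD}, the proof uses the color-position symmetry of Borodin and Bufetov \cite{BB}. The martingale in our proof corresponds to the linear coefficient of the polynomial duality in \cite{BD}.

\subsubsection{Proof Sketch}
Chaining Proposition~\ref{prop:increments} over all scales gives Theorem~\ref{thm:tail} and the tightness of $Y^T$. To identify the limit, we consider the empirical measure of the trajectories $X(i)$ near a fixed direction. By the directed landscape convergence of Aggarwal, Corwin and Hegde \cite{ACH}, its marginal at times $0$ and $t$ converges to $\mu_t$. Two-time marginals do not in general determine a measure on paths. Here they do, because by Proposition~\ref{prop:graph} the position at time $t$ is a function of the starting point. Integrating over the direction gives Theorem~\ref{thm:limit}.

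For the lower bounds we tilt the variables $\xi$ in Proposition~\ref{prop:speedlaw}. Moving the minimum of $S$ by $r\sigma t^{2/3}$ costs a relative entropy of at most about $r^3/3$. The conditional Borel--Cantelli lemma then produces infinitely many large deviations.

\subsection{Summary}
For all $0<b_1<b_2<1$ we obtain the scaling limit of $X_t-tU$, its tail exponent, and its almost sure order. We do not determine the value of the limit superior in Theorem~\ref{thm:lil}, and we do not claim that the constant $3^{1/3}$ is sharp.

\subsection{Structure}
Section~\ref{sec:coupling} collects estimates on height functions. Section~\ref{sec:upper} deduces the upper bounds from Proposition~\ref{prop:increments}, which is proved in Section~\ref{sec:increments}. Section~\ref{sec:limit} proves Proposition~\ref{prop:graph} and the scaling limit. Section~\ref{sec:lower} deduces the lower bounds from Proposition~\ref{prop:speedlaw}, which is proved in Section~\ref{sec:speedlaw}.

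\subsection{Notation}
Times and sites of the discrete model are integers. The letter $I$ always denotes a compact subinterval of $\cI$. The constants $C,c>0$ may depend on $b_1$, $b_2$ and $I$, and may change from line to line. We extend $\rho$ by $1$ to the left of $\cI$ and by $0$ to the right. It is then nonincreasing and Lipschitz, and $|\rho'|\ge c$ on $\cI$. The limit shape is $g(v)=\int_v^\infty\rho$. We write $\ell_t=\lceil t^{2/3}\rceil$. Finally, $\cF_t$ is the $\sigma$-algebra generated by the first- and second-class particles up to time $t$.

\section{The basic coupling and height function estimates}\label{sec:coupling}

In the \textbf{basic coupling} each vertex carries two independent coins, with parameters $b_1$ and $b_2$, and all processes use these coins to decide whether a crossing occurs. Applying a nondecreasing map to the classes commutes with the dynamics. Ordered single-class configurations stay ordered, and their difference moves as a set of second-class particles; see \cite[Section 2]{DH}.

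Let $(\eta^{x,s}_t)_{t\ge s}$ be the single-class process started at time $s$ with particles on $(-\infty,x]$, and let $\eta_t^{x,s}(J)$ be its number of particles in a set $J$. Thus $\eta^{i,0}$ consists of the particles of class at most $i$ in the packed process. Define
\[
h(x,s;y,t)=\eta^{x,s}_t\big((y,\infty)\big),\qquad \bar h(x,s;y,t)=h(x,s;y,t)-(t-s)\,g\Big(\frac{y-x}{t-s}\Big).
\]
Then
\begin{equation}\label{eq:count}
\eta^{x,s}_t\big((y,y']\big)=\int_y^{y'}\rho\Big(\frac{z-x}{t-s}\Big)dz+\bar h(x,s;y,t)-\bar h(x,s;y',t).
\end{equation}

\begin{proposition}[One-Point Tails]\label{prop:tails}
For $\tau=t-s\ge1$ and $\lambda\ge0$,
\begin{align}
\Pb[\bar h(x,s;y,t)\ge\lambda\tau^{1/3}]&\le Ce^{-c\lambda^{3/2}}&&\text{if }(y-x)/\tau\in I,\label{eq:high}\\
\Pb[\bar h(x,s;y,t)\le-\lambda\tau^{1/3}]&\le e^{-c\lambda^{3/2}}&&\text{for all }x,y.\label{eq:low}
\end{align}
\end{proposition}

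The bound \eqref{eq:high} is \cite[Proposition 1.7]{DH}. A bound of the form \eqref{eq:low} is due to Landon and Sosoe \cite[Theorem 2.7]{LS}. We need it in all directions and for all parameters, so we give the short argument in Appendix~\ref{ap:moment}.

\begin{lemma}[Averaging]\label{lem:average}
Let $\ell=\ell_t$ and let $J\subset tI$ be an interval of at most $\ell$ sites. Then $N=\#\{1\le i\le\ell:X_t(i)\in J\}$ satisfies $\E[N^2]\le Ct^{2/3}$. Consequently, for every event $E$,
\[
\frac1\ell\sum_{i=1}^\ell\Pb[X_t(i)\in J,\ E]\le Ct^{-1/3}\,\Pb[E]^{1/2}.
\]
\end{lemma}

\begin{proof}
Since $N\le\ell$, we may assume that $t$ is large. Apply \eqref{eq:count} to $N=\eta_t^{\ell,0}(J)-\eta_t^{0,0}(J)$. The two integrals differ by at most $C\ell^2/t\le Ct^{1/3}$. Each of the four other terms has $L^2$ norm at most $Ct^{1/3}$, by Proposition~\ref{prop:tails} for $I^\eps$. The second claim is the Cauchy--Schwarz inequality for $\E[N\ind_E]$.
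\end{proof}

We will use the geometric domination of \cite[Theorem 1.6 and Corollary 3.2]{DH}, which says the following. Consider a process with arbitrary first-class particles and finitely many second- and third-class particles, where one of these two classes has a single member. Suppose that initially all third-class particles are to the left of all second-class particles. Then at any fixed time, the number $G$ of particles of the other class that have changed sides with the single particle satisfies $\Pb[G\ge m]\le q^m$. The next lemma is the comparison made in \cite[Sections 5 and 6]{DH}.

\begin{lemma}[Comparison with a New Step]\label{lem:compare}
Fix $i\in\Z$ and $s<t$. There are random variables $G_i^\pm$ with $\Pb[G_i^\pm\ge m]\le q^m$ such that the following holds for all $x$ and all $J=(y,y']$.
\begin{enumerate}
\item If $x\le X_s(i)$ and $X_t(i)\le y$, then $\eta^{x,s}_t(J)-\eta^{i,0}_t(J)\le G_i^-$.
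\item If $X_s(i)\le x$ and $y'<X_t(i)$, then $\eta^{i,0}_t(J)-\eta^{x,s}_t(J)\le G_i^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), relabel at time $s$. The classes below $i$ become first class and particle $i$ becomes second class. All other sites to the left of $X_s(i)$ receive third-class particles, and the remaining sites are holes. The second-class particle still follows $X(i)$. The union of the three classes dominates $\eta^{x,s}$, and the union of the first two is $\eta^{i,0}$. So the difference in (1) is at most the number of third-class particles in $J$. This is at most the number $G_i^-$ of third-class particles to the right of $X_t(i)$.

For (2), the classes below $i$ become first class if they are to the left of $X_s(i)$ and second class otherwise. Particle $i$ becomes third class, and the remaining sites are holes. The first class is dominated by $\eta^{x,s}$, and the union of the three classes is $\eta^{i,0}$. Take $G_i^+$ to be the number of second-class particles to the left of $X_t(i)$.
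\end{proof}

\begin{lemma}[Maximal Inequality]\label{lem:max}
If $J\subset tI$ is an interval of at most $\ell_t$ sites, then
\[
\Pb\Big[\min_{z\in J}\bar h(0,0;z,t)\le-\lambda t^{1/3}\Big]\le Ce^{-c\lambda^{3/2}}.
\]
\end{lemma}

\begin{proof}
The configuration $\max(\eta^{0,0}_t,\eta^{z,t}_t)$ dominates $\eta_t^{0,0}$, and it exceeds $\eta^{z,t}_t$ by exactly $h(0,0;z,t)$ particles. Running it until time $2t$ gives
\[
h(0,0;y,2t)\le h(0,0;z,t)+h(z,t;y,2t).
\]
Fix $z_0\in J$ and take $y=2z_0$. For $z\in J$ the same inequality holds for $\bar h$ with an additive error $Ct^{1/3}$, because $g'$ is Lipschitz. Choose $z$ to be a minimizer in the statement. It depends only on the rows below $t$. So by \eqref{eq:high}, given these rows, $\bar h(z,t;y,2t)\le Ct^{1/3}$ with probability at least $\frac12$. The probability in the statement is therefore at most $2\Pb[\bar h(0,0;y,2t)\le(C-\lambda)t^{1/3}]$, and \eqref{eq:low} applies.
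\end{proof}

\section{From speed increments to the upper bounds}\label{sec:upper}

In this section we assume Proposition~\ref{prop:increments}. We first control the speed on one dyadic block of times.

\begin{lemma}\label{lem:block}
There is $\theta_0=\theta_0(I)>0$ such that for every power of two $L$ and every $\theta\in(0,\theta_0]$, the following holds with probability at least $1-Ce^{-c\theta^3L}$. If $V_L\in I$ or $V_{2L}\in I$, then
\begin{equation}\label{eq:modulus}
|V_t-V_s|\le C\theta\left(\Big(\frac{t-s}{L}\Big)^{1/4}+\theta^{1/3}\right)\quad\text{for all }L\le s\le t\le 2L.
\end{equation}
\end{lemma}

\begin{proof}
Take $\theta_0=\eps/7$ and put $r=\theta L^{1/3}$. We may assume $r\ge1$. Let $n$ be the largest integer with $2^{3n/4}\theta\le\frac12$. Then $2^n\le L$ and $2^{-n}\le C\theta^{4/3}$. For $0\le j\le n$ put $\tau_j=2^{-j}L$, and call $[L,2L]\cap\tau_j\Z$ the grid of level $j$.

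At each point $s<2L$ of this grid, apply \eqref{eq:incr} with $I^{2\eps}$, $\tau_j$ and $2^{j/4}r$. The choice of $n$ ensures that $2^{j/4}r\le\tau_j^{1/2}s^{-1/6}$. Outside an event of probability at most $\sum_jC2^{3j/2}\exp(-c2^{3j/4}r^3)\le Ce^{-cr^3}$, we obtain for all such $j$ and $s$ that
\begin{equation}\label{eq:grid}
V_s\in I^{2\eps}\quad\Longrightarrow\quad|V_{s+\tau_j}-V_s|\le2^{-j/4}\theta .
\end{equation}
We also discard the event in \eqref{eq:enter} with $s=L$. Either hypothesis of the lemma then gives $V_L\in I^\eps$.

By induction on $j$, each point $s$ of level $j$ satisfies $|V_s-V_L|\le\theta\sum_{i\le j}2^{-i/4}\le7\theta\le\eps$. Hence the conclusion of \eqref{eq:grid} always holds. Two points $s<t$ of level $n$ can be joined by at most two steps of each level $j$ with $\tau_j\le t-s$, which gives \eqref{eq:modulus} for such points. Finally, let $t$ lie between consecutive points $s_0<s_1$ of level $n$. Since $X$ is nondecreasing, $V_{s_0}s_0/s_1\le V_t\le V_{s_1}s_1/s_0$. Therefore $|V_t-V_{s_0}|\le2^{-n/4}\theta+C2^{-n}\le C\theta^{4/3}$.
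\end{proof}

\begin{lemma}\label{lem:iterate}
There is $c_0=c_0(I)>0$ such that for all positive numbers $(\theta_k)_{k\ge k_0}$ with sum at most $c_0$, the following holds with probability at least $1-C\sum_{k\ge k_0}\exp(-c\theta_k^32^k)$. If $V_{2^{k_0}}\in I$ or $U\in I$, then for all $k\ge k_0$,
\[
V_{2^k}\in I^\eps\qquad\text{and}\qquad\sup_{t\ge2^k}|V_t-U|\le C\sum_{j\ge k}\theta_j .
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:block} with $I^\eps$, $L=2^k$ and $\theta=\theta_k$ for every $k\ge k_0$. Then $V$ oscillates by at most $C\theta_k$ on $[2^k,2^{k+1}]$, provided that it lies in $I^\eps$ at one of the two endpoints. Choose $c_0$ so that these oscillations add up to at most $\eps/2$. If $V_{2^{k_0}}\in I$, upward induction shows that $V_{2^k}\in I^\eps$ for all $k\ge k_0$. If $U\in I$, then $V_{2^k}\in I^{\eps/2}$ for all large $k$, and downward induction gives the same conclusion. Summing the oscillations finishes the proof.
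\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
After changing $C$ and $c$, it suffices to treat the threshold $C_1rT^{2/3}$ for $1\le r\le c_1T^{1/3}$, where $C_1$ is large and $c_1$ is small. Choose $k_0$ with $rT^{2/3}\le2^{k_0}<2rT^{2/3}\le T$, and set
\[
\theta_k=r2^{-k/3}\max\big(2^k/T,\,T/2^k\big)^{1/6}.
\]
Since $\theta_{k+1}\le2^{-1/6}\theta_k$, we have $\sum_{j\ge k}\theta_j\le C\theta_k$. Also $\theta_{k_0}\le(rT^{-1/3})^{1/2}$, so Lemma~\ref{lem:iterate} applies when $c_1$ is small. Its exceptional probability is at most
\[
C\sum_k\exp\Big(-cr^3\max\big(2^k/T,\,T/2^k\big)^{1/2}\Big)\le Ce^{-cr^3}.
\]
Suppose that its conclusion holds and $U\in I$. For $k\ge k_0$ and $2^k\le t\le\min(2^{k+1},T)$ we get
\[
|X_t-tU|\le C2^k\theta_k=CrT^{1/6}2^{k/2}\le CrT^{2/3}.
\]
For $t\le2^{k_0}$, both $X_t$ and $tU$ lie in $[0,\kappa2^{k_0}]$, so the same bound holds.
\end{proof}

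\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:lil}]
Use Theorem~\ref{thm:tail} with $T=2^k$ and $r=A(\log k)^{1/3}$. For large $A=A(I)$ the probabilities are summable, so the limit superior is almost surely finite on $\{U\in I\}$. Countably many such intervals cover $\cI$.
\end{proof}

\begin{corollary}[Tightness]\label{cor:tight}
The processes $Y^T$ are tight. Every subsequential limit $(U,Y)$ of $(U,Y^T)$ satisfies $Y(n)/n\to0$ almost surely.
\end{corollary}

\begin{proof}
It suffices to argue on $\{U\in I\}$. For fixed $\delta,r>0$ and large $T$, Theorem~\ref{thm:tail} gives $\sup_{s\le\delta}|Y^T(s)|\le Cr\delta^{2/3}$ outside an event of probability $Ce^{-cr^3}$. This controls $Y^T$ near $0$ and bounds it on compact sets. With $\delta=n$ and $r=n^{1/12}$, it also gives the second claim by the Borel--Cantelli lemma.

For fixed $\delta\in(0,1)$, the interval $[\delta T,T/\delta]$ is covered by boundedly many dyadic blocks. Apply Lemma~\ref{lem:block} to each, with $I^\eps$ and $\theta=rL^{-1/3}$. Outside an event of probability $C_\delta e^{-cr^3}+o(1)$, all $s,t$ in this interval satisfy
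\[
|V_t-V_s|\le C_\delta\, rT^{-1/3}\big((|t-s|/T)^{1/4}+o(1)\big).
\]
Since $X_t-tU=t(V_t-U)$, this gives the required modulus of continuity.
\end{proof}

\section{From height functions to speed increments}\label{sec:increments}

\begin{proof}[Proof of Proposition~\ref{prop:increments}]
We begin with \eqref{eq:incr}. Put
\[
t=s+\tau,\qquad\delta=r\tau^{-1/2}s^{1/6}\le1,\qquad d=\lceil\tau^{1/2}s^{1/6}\rceil,\qquad\ell=\ell_s .
\]
After replacing $r$ by $\eps r$ and changing the constants, we may assume that $\delta\le\eps$ and $r\ge100$. Since $\tau\le s$, we then have
\begin{equation}\label{eq:sizes}
d\le\ell,\qquad d\le\frac{\delta\tau}{50},\qquad\frac\ell s\le\frac{\delta}{50},\qquad \delta^2\tau=r^2s^{1/3}\ge r^3 .
\end{equation}
Let $v_i=(X_s(i)-i)/s$ and define
\[
B_i^\pm=\big\{v_i\in I,\ \pm(X_t(i)-X_s(i)-\tau v_i)\ge\delta\tau\big\}.
\]
The probabilities of these events do not depend on $i$. Since $t(V_t-V_s)=X_t-X_s-\tau V_s$, the event in \eqref{eq:incr} is contained in $B_0^-\cup B_0^+$.

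\medskip
\textbf{Step 1. An interval to the right of the particle.} Suppose that $B_i^-$ occurs for some $1\le i\le\ell$. Choose $x\in d\Z$ with $X_s(i)\in(x,x+d]$, and put $v=x/s$. By \eqref{eq:sizes} we have $|v-v_i|\le\delta/25$, and hence
\[
X_t(i)\le x+d+\tau v_i-\delta\tau\le x+\tau(v-\delta/2).
\]
Let $J_x=(y,y']$ be the longest interval with integer endpoints in $[x+\tau(v-\frac\delta2),\,x+\tau(v-\frac\delta4)]$. Its length is at least $\delta\tau/8$. By Lemma~\ref{lem:compare}(1) and $\eta^{i,0}\le\eta^{\ell,0}$,
\begin{equation}\label{eq:excess}
\eta^{x,s}_t(J_x)-\eta^{\ell,0}_t(J_x)\le G_i^- .
\end{equation}
The left side depends on $i$ only through $x$.

\medskip
\textbf{Step 2. The new step is denser on this interval.} Fix any $x\in d\Z$ such that $v=x/s$ is within $\delta/25$ of $I$. For $z=x+\tau(v-w)$ with $w\in[\frac\delta4,\frac\delta2]$,
\[
\frac{z-x}\tau=v-w,\qquad\frac{z-\ell}{t}=v-\frac{w\tau}t-\frac\ell t\ge v-\frac w2-\frac\delta{50}.
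\]
Both directions lie in $I^\eps$, and the second exceeds the first by at least $\delta/10$. So the integrals in \eqref{eq:count} contribute at least $2m$ to the left side of \eqref{eq:excess}, where $m=c\delta^2\tau=cr^2s^{1/3}$. Let $E_x$ be the event that this left side is less than $m$. On $E_x$, one of four values of $\bar h$ exceeds $m/4$ in absolute value. Since $\tau,t\le2s$, Proposition~\ref{prop:tails} gives $\Pb[E_x]\le Ce^{-cr^3}$.

\medskip
\textbf{Step 3. Averaging.} By Step 1,
\[
\Pb[B_i^-]\le\Pb[G_i^-\ge m]+\sum_x\Pb\big[X_s(i)\in(x,x+d],\ E_x\big],
\]
where $x$ runs over the at most $Cs/d$ values allowed in Step 2. Average over $1\le i\le\ell$ and use Lemma~\ref{lem:average} and \eqref{eq:sizes}. This yields
\[
\Pb[B_0^-]\le q^m+C\,\frac sd\,s^{-1/3}e^{-cr^3}\le C(s/\tau)^{1/2}e^{-cr^3}.
\]

For $B_i^+$, choose $x\in d\Z$ with $X_s(i)\in(x-d,x]$. Then $X_t(i)>x+\tau(v+\frac\delta2)$, and we take $J_x$ in $[x+\tau(v+\frac\delta4),\,x+\tau(v+\frac\delta2)]$. Lemma~\ref{lem:compare}(2) gives $\eta_t^{0,0}(J_x)-\eta_t^{x,s}(J_x)\le G_i^+$. For $z=x+\tau(v+w)$ we have $(z-x)/\tau=v+w$ and $v\le z/t\le v+w/2$. Steps 2 and 3 now apply without change, which proves \eqref{eq:incr}.

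\medskip
\textbf{Step 4. Proof of \eqref{eq:enter}.} Write $I=[a,b]$ and assume that $s$ is large. Let $x=\lfloor(b+\eps)s\rfloor$, and let $J$ be the longest interval with integer endpoints in $[2bs,(2b+\eps)s]$. If $V_s>b+\eps$ and $V_{2s}\le b$, then Lemma~\ref{lem:compare}(1) gives $\eta_{2s}^{x,s}(J)-\eta^{0,0}_{2s}(J)\le G_0^-$. For $z\in J$ we have $\frac z{2s}-\frac{z-x}s\ge\frac\eps2-\frac1s$, and both directions lie in $I^\eps$. By \eqref{eq:count} and Proposition~\ref{prop:tails}, the difference of the two counts is at least $cs$ with probability at least $1-Ce^{-cs}$. This case therefore has probability at most $Ce^{-cs}+q^{cs}$. The case $V_s<a-\eps$, $V_{2s}\ge a$ follows in the same way from Lemma~\ref{lem:compare}(2), with $x=\lceil(a-\eps)s\rceil$ and $J$ in $[(2a-\eps)s,2as-1]$.
\end{proof}

\section{From shock measures to the scaling limit}\label{sec:limit}

\begin{proof}[Proof of Proposition~\ref{prop:graph}]
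The law of $\cL(a,0;y,t)$ as a function of $(a,y)$ is invariant under exchanging the two variables \cite{DOV}. So we may instead count the $y$ for which there are two points $(a,y)$ and $(a',y)$ in the support, with $a<a'$. Given such points, choose rationals $a_1<a<a_2<a'<a_3$ and put $F_i=\cL(a_i,0;\cdot,t)$. The functions $F_2-F_1$ and $F_3-F_2$ are nondecreasing, and neither is constant in any neighborhood of $y$. Call a point with this property exceptional. It suffices to show, for fixed $a_1<a_2<a_3$ and $b>0$, that $(-b,b)$ almost surely contains only countably many exceptional points.

Let $B_1,B_2,B_3$ be independent Brownian motions of variance $2$, started from $0$ at time $-b-1$. By Dauvergne \cite[Theorem 1.1]{Dau}, the increments of $(F_i)_{i\le3}$ on $[-b,b]$ are absolutely continuous with respect to those of the last passage values across $B_1,B_2,B_3$ from $(-b-1,i)$ to $(y,1)$. We may therefore assume that the $F_i$ are these last passage values. Let $D_i=B_{i+1}-B_i$ and let $M_i$ be the running maximum of $D_i$. Then
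\[
F_1=B_1,\qquad F_2=B_1+M_1,\qquad F_3(y)=B_1(y)+\max_{z\le y}\big(D_1(z)+M_2(z)\big).
\]
It follows that $F_3-F_2\le M_2$, with equality wherever $D_1=M_1$.

The pair $(D_1,D_2)$ is a linear image of a planar Brownian motion, and the negative quadrant is the image of a cone of angle $\pi/3$. Planar Brownian motion almost surely has no positive time at which its whole past lies in a given cone of angle less than $\pi/2$, translated to have its apex at the current position \cite{Bur,Shi}. So there is no $y\in(-b,b)$ at which both $D_1=M_1$ and $D_2=M_2$.

Now let $y$ be exceptional. As $M_1$ is not locally constant at $y$, we have $D_1(y)=M_1(y)$. Hence $D_2(y)<M_2(y)$, and $M_2$ is constant near $y$. The nondecreasing function $F_3-F_2$ is at most $M_2$ and equals it at $y$, so it is constant on a right neighborhood of $y$. Thus $y$ is the left endpoint of a maximal interval on which $F_3-F_2$ is constant. There are only countably many such intervals.
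\end{proof}

We now state the convergence result that we use. For $v\in\cI$ write $\sigma=\sigma(v)$ and $\beta=\frac12|\rho'(v)|\sigma^2$.

\begin{theorem}[{\cite[Theorem 2.23]{ACH}}]\label{thm:ACH}
Fix $v\in\cI$. As $T\to\infty$, the random variables
\[
\frac{tTg(v)-\rho(v)\sigma T^{2/3}(y-a)-h\big(\lfloor\sigma T^{2/3}a\rfloor,0;\lfloor vtT+\sigma T^{2/3}y\rfloor,\lfloor tT\rfloor\big)}{\beta T^{1/3}},
\]
indexed by $a,y\in\R$ and $t>0$, converge in finite-dimensional distributions to $\cL(a,0;y,t)$.
\end{theorem}

In \cite{ACH} time runs horizontally. To pass to our convention one exchanges the two axes and also exchanges particles with holes, which preserves the weights and the basic coupling. The constant $\beta$ is the Tracy--Widom scale of \cite[Theorem 1.2]{BCG}, and the relation $\beta=\frac12g''\sigma^2$ normalizes the parabola.

Fix $t_0=1$ and positive rationals $t_1,\dots,t_k$. Under $\widehat\Pb$ put $Z(t)=\phi_t(a)-a-t(y-a)$. Let $\nu$ be the law of $(Z(t_1),\dots,Z(t_k))$ restricted to the event that all entries are defined. At this point we only know that $\nu$ has mass at most one.

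Fix a continuous, compactly supported function $F\ge0$ on $\R^k$, and set
\[
\widehat F(a,y_0,\dots,y_k)=\ind_{[0,1]^2}(a,y_0)\,F\Big(\big(y_j-a-t_j(y_0-a)\big)_{j=1}^k\Big).
\]
Let $\Lambda_v^T$ be the random measure on $\R^{k+2}$ that has, for each $i\in\Z$, an atom of mass $\beta^{-1}T^{-1/3}$ at the point
\[
a=\frac i{\sigma T^{2/3}},\qquad y_j=\frac{X_{\lfloor t_jT\rfloor}(i)-vt_jT}{\sigma T^{2/3}}\quad(0\le j\le k).
\]

\begin{lemma}\label{lem:local}
For every $v\in\cI$ we have $\limsup_{T\to\infty}\E[\Lambda_v^T(\widehat F)]\le2\nu(F)$. Moreover, $\E[\Lambda_v^T(\widehat F)]$ is bounded uniformly in $v\in I$ and large $T$.
\end{lemma}

\begin{proof}
Let $\mu_j^T$ be the marginal of $\Lambda_v^T$ in the coordinates $(a,y_j)$. For integers $x<x'$ and $z<z'$,
\[
\#\{i\in(x,x']:X_t(i)\in(z,z']\}=h(x',0;z,t)+h(x,0;z',t)-h(x,0;z,t)-h(x',0;z',t).
\]
By Theorem~\ref{thm:ACH} and \eqref{eq:shock}, the masses of rectangles converge jointly in law. Hence $(\mu_j^T)_j$ converges in law to $(\mu_{t_j})_j$ for the vague topology. By Lemma~\ref{lem:average} and translation invariance, the $\mu_0^T$-mass of a fixed compact set is bounded in $L^2$, uniformly in $v\in I$ and large $T$. This proves the second claim. It also shows that the measures $\Lambda_v^T$ are tight and that the variables $\Lambda_v^T(\widehat F)$ are uniformly integrable.

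Pass to a subsequence that attains the limit superior. By the Skorokhod representation theorem we may assume, along a further subsequence, that $(\Lambda_v^T,(\mu_j^T)_j)\to(\Lambda,(\mu_{t_j})_j)$ vaguely, almost surely. For continuous, compactly supported functions $f\ge0$ on $\R^2$ and $0\le\psi\le1$ on $\R^{k+2}$,
\[
\int f(a,y_j)\,\psi\,d\Lambda=\lim\int f(a,y_j)\,\psi\,d\Lambda_v^T\le\mu_{t_j}(f).
\]
So the $(a,y_j)$-marginal of $\Lambda$ is at most $\mu_{t_j}$. The measure $\mu_{t_j}$ gives no mass to vertical lines, so Proposition~\ref{prop:graph} implies that $y_j=\phi_{t_j}(a)$ holds $\Lambda$-almost everywhere. Using the bound on the marginal for $j=0$, we obtain
\[
\Lambda(\widehat F)\le\int_{[0,1]^2}F\big(Z(t_1),\dots,Z(t_k)\big)\,\mu_1(da,dy),
\]
where the integrand is taken to be $0$ if it is undefined. The right side has expectation $2\nu(F)$. Since $\widehat F$ is upper semicontinuous with compact support, $\limsup\Lambda_v^T(\widehat F)\le\Lambda(\widehat F)$. Uniform integrability lets us take expectations.
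\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}, except the lower bound in \eqref{eq:Gammatail}]
Put
\[
\Delta^T=T^{-2/3}\big(X_{\lfloor t_jT\rfloor}-t_jX_T\big)_{j=1}^k .
\]
Each $X(i)-i$ has the law of $X$, and $\frac12|\rho'(v)|/\beta=\sigma^{-2}$. Therefore
\begin{equation}\label{eq:campbell}
\tfrac12|\rho'(v)|\,\E[\Lambda_v^T(\widehat F)]=\E\big[K_T(v,V_T)\,F(\Delta^T/\sigma(v))\big],
\end{equation}
where, with $\sigma=\sigma(v)$,
\[
K_T(v,u)=\frac{\#\big\{i\in\Z:\ i,\ i+(u-v)T\in[0,\sigma T^{2/3}]\big\}}{\sigma^2T^{1/3}}
=\frac{T^{1/3}}{\sigma}\Big(1-\frac{T^{1/3}|u-v|}{\sigma}\Big)_++O(T^{-1/3}).
\]
Let $f\ge0$ be continuous with compact support in $\cI$, and integrate \eqref{eq:campbell} against $f(v)\,dv$. The kernel $K_T$ is an approximate identity, the function $(v,w)\mapsto f(v)F(w/\sigma(v))$ is uniformly continuous, and $V_T\to U$. So the integral of the right side is $\E[f(U)F(\Delta^T/\sigma(U))]+o(1)$. On the left side we use Lemma~\ref{lem:local}, the reverse Fatou lemma, and the fact that $|\rho'|$ is the density of $U$. This gives
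\begin{equation}\label{eq:onesided}
\limsup_{T\to\infty}\E\big[f(U)F(\Delta^T/\sigma(U))\big]\le\E[f(U)]\,\nu(F).
\end{equation}

Let $(U,Y)$ be a subsequential limit from Corollary~\ref{cor:tight}, and put $\widetilde Z(t)=Y(t)-tY(1)$. Along the subsequence, $(U,\Delta^T/\sigma(U))$ converges in law to $(U,(\widetilde Z(t_j))_{j=1}^k)$. By \eqref{eq:onesided}, the law of this pair is at most the product of the law of $U$ with $\nu$. The former has mass one and the latter has mass at most one, so they are equal. Thus $\widehat\Pb$-almost surely $Z$ is defined at all positive rationals. Moreover, on the rationals $\widetilde Z$ is independent of $U$ and has the law of $Z$.

By Corollary~\ref{cor:tight}, $\widetilde Z(n)/n\to-Y(1)$, so that $Y(t)=\widetilde Z(t)-t\lim_n\widetilde Z(n)/n$. The same operation applied to $Z$ produces $\phi_t(a)-a-t\lim_n\phi_n(a)/n$. Hence $\Gamma$ is well defined, and $Y$ is a copy of $\Gamma$ that is independent of $U$. This proves the convergence.

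The identity $Y^{mT}(s)=m^{-2/3}Y^T(ms)$ gives self-similarity for integer factors. It extends to rational factors, and then to all factors by continuity. The reflection $x\mapsto1-x$ of space preserves $\widehat\Pb$ and sends $\Gamma$ to $-\Gamma$. The upper bound in \eqref{eq:Gammatail} follows from Theorem~\ref{thm:tail} and the independence of $\Gamma$ and $U$.
\end{proof}

\section{From the conditional law of the speed to the lower bounds}\label{sec:lower}

In this section we assume Proposition~\ref{prop:speedlaw}. Let $\eta_t=\eta_t^{-1,0}$ be the configuration of first-class particles, and let $\ell=\ell_t$. We first define events on which $\eta_t$ is regular as seen from $X_t$.

\begin{definition}
Let $A_t^+(K)$ be the event that some site $x\in[X_t+\ell,X_t+2\ell]$ satisfies
\[
\sum_{z<j\le x}\big(\eta_t(j)-\rho(j/t)\big)\ge-K(x-z)t^{-1/3}\quad\text{for all }z\le X_t .
\]
Let $A_t^-(K)$ be the event that some site $x\in[X_t-2\ell,X_t-\ell]$ satisfies
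\[
\sum_{x<j\le z}\big(\eta_t(j)-\rho(j/t)\big)\le K(z-x)t^{-1/3}\quad\text{for all }z\ge X_t .
\]
\end{definition}

\begin{lemma}\label{lem:regular}
As $K\to\infty$, we have $\sup_{t\ge1}\Pb[V_t\in I,\ A_t^\pm(K)^c]\to0$.
\end{lemma}

\begin{proof}
The events always hold when $K\ge t^{1/3}$, so we may assume that $t$ is large. For $x\in tI^\eps$, let $E_x$ be the event that
\[
\bar h(0,0;z,t)-\bar h(0,0;x,t)<-\tfrac K2|z-x|t^{-1/3}\quad\text{for some $z$ with }|z-x|\ge\ell .
\]
On $E_x$, either $\bar h(0,0;x,t)\ge\frac K4t^{1/3}$, or $\bar h(0,0;z,t)\le-\frac K4|z-x|t^{-1/3}$ for such a $z$. The first possibility is controlled by \eqref{eq:high}. For the $z$ with $n\ell\le|z-x|<(n+1)\ell$ and $|z-x|\le\eps t$, we use Lemma~\ref{lem:max} with $\lambda=Kn/4$. For each $z$ with $|z-x|>\eps t$, the bound \eqref{eq:low} gives a probability of at most $\exp(-cK^{3/2}|z-x|^{1/2})$. Summing, we find $\Pb[E_x]\le Ce^{-cK^{3/2}}$ for $K\ge1$.

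Now consider the translate of the event in the lemma to particle $i$, where $1\le i\le\ell$. It involves $X_t(i)$, the configuration $\eta_t^{i-1,0}\ge\eta_t^{0,0}$, and the profile $\rho((j-i)/t)$. Choose $x\in\ell\Z$ with $X_t(i)\in(x-2\ell,x-\ell]$. If $E_x$ fails, then by \eqref{eq:count} and the Lipschitz property of $\rho$, all $z\le X_t(i)$ satisfy
\[
\sum_{z<j\le x}\Big(\eta^{i-1,0}_t(j)-\rho\big(\tfrac{j-i}t\big)\Big)\ge-\big(\tfrac K2+C\big)(x-z)t^{-1/3}.
\]
So for large $K$ the translate of $A_t^+(K)$ holds. There are at most $Ct^{1/3}$ possible values of $x$. Averaging over $i$ with Lemma~\ref{lem:average} bounds the probability in the statement by $C\max_x\Pb[E_x]^{1/2}$. For $A_t^-(K)$, choose $x\in\ell\Z$ with $X_t(i)\in(x+\ell,x+2\ell]$, use $\eta_t^{i-1,0}\le\eta_t^{\ell,0}$, and define $E_x$ with $\bar h(\ell,0;\cdot,t)$.
\end{proof}

\begin{proposition}[Conditional Deviations]\label{prop:deviation}
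For every $\gamma>\frac13$ there is $r_0=r_0(\gamma,I)$ such that the following holds for $r_0\le r\le\log t$. On the event $\{V_t\in I\}\cap A_t^\pm(\sqrt r)$,
\[
\Pb\big[\pm(X_t-tU)\ge r\sigma(V_t)t^{2/3}\,\big|\,\cF_t\big]\ge e^{-\gamma r^3}.
\]
\end{proposition}

\begin{proof}
Put $K=\sqrt r$ and $\sigma=\sigma(V_t)$, and let $x$ be a site as in the definition of $A_t^\pm(K)$. Below, $o(1)$ refers to $r\to\infty$, uniformly in $t\ge e^r$ and in the configuration.

Consider the plus sign and let $u=V_t-r\sigma t^{-1/3}$. Apply Proposition~\ref{prop:speedlaw} to $(\eta_t,X_t)$ with a sufficiently large $R\ge x$. The variable $u$ takes countably many values and $U$ has no atoms, so the Markov property gives
\[
\Pb[U\le u\mid\cF_t]=\E_\xi[1-p(\xi)],
\]
where $\E_\xi$ and $\Pb_\xi$ refer to $\xi$ alone. Let $D$ be the event that
\[
S(z)-S(x)\ge K(x-z)t^{-1/3}\quad\text{for all }-1\le z\le X_t .
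\]
On $D$, the first bound in \eqref{eq:pbounds} gives $p\le\sum_{n\ge\ell}q^{Knt^{-1/3}}\le\frac12$ for large $r$. It remains to show that $\Pb_\xi[D]\ge e^{-(1/3+o(1))r^3}$.

Let $\Q$ be the law under which the $\xi(j)$ are independent with means
\[
\rho_j=\min\big(\rho(u),\,\rho(j/t)-3Kt^{-1/3}\big)\quad(j\le x),\qquad\rho_j=\rho(u)\quad(j>x).
\]
By the choice of $x$, for $z\le X_t$,
\[
S(x)-S(z)\le\sum_{z<j\le x}(\xi(j)-\rho_j)-2K(x-z)t^{-1/3}.
\]
Put $w=Kt^{-1/3}$ and $M_n=\sum_{x-n<j\le x}(\xi(j)-\rho_j)$. If $D$ fails, then $M_n\ge wn$ for some $n\ge\ell$. By Hoeffding's lemma, $\exp(4wM_n-2w^2n)$ is a $\Q$-supermartingale. The maximal inequality gives $\Q[D^c]\le e^{-2w^2\ell}\le e^{-2r}$.

Next we bound the relative entropy $H$ of $\Q$ with respect to $\Pb_\xi$. Write $j=ut+yt^{2/3}$. We have $\rho_j=\rho(u)$ unless $-CK\le y\le r\sigma+4$, and in that range
\[
0\le\rho(u)-\rho_j\le(1+o(1))\,|\rho'(V_t)|\,(y_++CK)\,t^{-1/3}.
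\]
Expand the Bernoulli entropies to second order, with $\rho$ and $\rho'$ evaluated at $V_t$. By \eqref{eq:sigma},
\[
H\le(1+o(1))\,\frac{(\rho')^2}{2\rho(1-\rho)}\cdot\frac{(r\sigma+CK)^3}{3}=(1+o(1))\frac{r^3}3 .
\]
The entropy inequality $\log\Pb_\xi[D]\ge-(H+\log2)/\Q[D]$ now gives the claim.

For the minus sign take $u=V_t+r\sigma t^{-1/3}$. Let $D$ be the event that $S(z)-S(x)\ge K(z-x)t^{-1/3}$ for all $X_t\le z\le R$. On $D$, the second bound in \eqref{eq:pbounds} gives $p\ge\frac12$. Use the means $\rho_j=\max(\rho(u),\rho(j/t)+3Kt^{-1/3})$ for $j>x$ and $\rho_j=\rho(u)$ for $j\le x$. The bounds on $\Q[D^c]$ and $H$ are the same as before.
\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{eq:Gammatail}]
Fix $\gamma>\frac13$ and choose $I$ with $\Pb[U\in I]>\frac34$. For large $r$ and all sufficiently large $t$, Lemma~\ref{lem:regular} and Proposition~\ref{prop:deviation} give
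\[
\Pb\big[V_t\in I,\ X_t-tU\ge r\sigma(V_t)t^{2/3}\big]\ge\tfrac12e^{-\gamma r^3}.
\]
Since $\sigma(V_t)\to\sigma(U)$, letting $t\to\infty$ yields $\Pb[\Gamma(1)\ge r]\ge\frac12e^{-\gamma r^3}$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:lil}]
Fix a sign, an interval $I$, and $0<\alpha<3$. Choose $\gamma>\frac13$ and $\delta>0$ with $\alpha\gamma(1+\delta)<1$, and put
\[
k_n=\lceil n^{1+\delta}\rceil,\qquad t_n=2^{k_n},\qquad r_n=(\alpha\log\log t_n)^{1/3}.
\]
We only consider large $n$, for which $e^{-\gamma r_n^3}\ge1/n$. To obtain adapted events, we replace $U$ by $V_{t_{n+1}}$. Define
\begin{align*}
B_n&=\big\{V_{t_n}\in I,\ \pm(V_{t_n}-V_{t_{n+1}})\ge(r_n\sigma(V_{t_n})-1)t_n^{-1/3}\big\}\in\cF_{t_{n+1}},\\
C_n&=\big\{V_{t_n}\in I,\ |V_{t_{n+1}}-U|>t_n^{-1/3}\big\},\\
N_n&=\{V_{t_n}\in I\}\cap A_{t_n}^\pm(\sqrt{r_n})^c .
\end{align*}
Proposition~\ref{prop:deviation} gives
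\begin{equation}\label{eq:BC}
\Pb[B_n\mid\cF_{t_n}]\ge\frac{\ind_{\{V_{t_n}\in I\}}-\ind_{N_n}}{n}-\Pb[C_n\mid\cF_{t_n}].
\end{equation}

Apply Lemma~\ref{lem:iterate} with starting index $k_n$ and $\theta_k=k2^{-k/3}$. Since $k_{n+1}-k_n\ge n^\delta-1$, we have $C\sum_{k\ge k_{n+1}}\theta_k\le t_n^{-1/3}$ for large $n$. Hence $\Pb[C_n]\le Ce^{-ck_n^3}$. So almost surely only finitely many $C_n$ occur, and $\sum_n\Pb[C_n\mid\cF_{t_n}]<\infty$. By Lemma~\ref{lem:regular}, $\Pb[N_n]\to0$. Fatou's lemma then shows that almost surely
\[
\liminf_{m\to\infty}\frac1{\log m}\sum_{n\le m}\frac{\ind_{N_n}}n=0 .
\]

Suppose that $U$ lies in the interior of $I$. Then $V_{t_n}\in I$ for all large $n$, and \eqref{eq:BC} gives $\sum_n\Pb[B_n\mid\cF_{t_n}]=\infty$. By L\'evy's conditional Borel--Cantelli lemma, $B_n\setminus C_n$ occurs infinitely often. For each such $n$,
\[
\pm(X_{t_n}-t_nU)\ge(r_n\sigma(V_{t_n})-2)\,t_n^{2/3}.
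\]
The limit superior is therefore at least $\alpha^{1/3}\sigma(U)$. Finally let $\alpha\uparrow3$ and $I\uparrow\cI$.
\end{proof}

\section{Color-position symmetry and the conditional law of the speed}\label{sec:speedlaw}

We need two known facts. The first concerns the speeds $U(i)=\lim_tX_t(i)/t$ in the packed process. For $u\in\cI$,
\begin{equation}\label{eq:iid}
\text{the variables }\ind_{\{U(i)>u\}},\ i\in\Z,\text{ are i.i.d.\ Bernoulli}(\rho(u)).
\end{equation}
Indeed, by \cite[Propositions 7.1 and 7.4]{DH} the reflection of this sequence is ergodic under translations and stationary for the single-class dynamics. Such a law is a Bernoulli product measure by \cite[Theorem 3.6]{Agg}, and its density is $\Pb[U>u]=\rho(u)$.

The second fact concerns permutations of a finite interval of integers, viewed as arrangements of classes on positions. The \textbf{random swap} $W_k(w)$ exchanges the classes at positions $k$ and $k+1$ with probability $w$ if the smaller one is at $k$, and with probability $qw$ otherwise. Suppose that a finite sequence of random swaps turns the identity into $\pi$. The \textbf{color-position symmetry} \cite[Theorem 2.2]{BB} states that the same swaps, applied to the identity in the reverse order, produce a permutation with the law of $\pi^{-1}$.

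\begin{proof}[Proof of Proposition~\ref{prop:speedlaw}]
\textbf{Step 1. Definition of $p$.} Let $n$ be large enough that $y=\lfloor un\rfloor\ge R$, and consider the box $[0,y]\times[0,n-1]$. Number its incoming edges $-n,\dots,y$ from the top left to the bottom right. Number the edges across every later down-right cut in the same way. Updating a vertex is then a swap $W_k(b_2)$, and updating the whole box is a sequence $\mathbf W$ of such swaps. A particle is to the right of $y$ at time $n$ exactly when it leaves through the right side, that is, when its final position exceeds $y-n$.

Let $a$ be the number of first-class particles in $[0,R]$. The sorted configuration has first-class particles on the sites below $a$, the second-class particle at $a$, and holes above $a$. Our initial configuration is reached from the sorted one by exchanges across bonds $(k_1,k_1+1),\dots,(k_m,k_m+1)$ of $[0,R]$, each of which moves a strictly smaller class to the right. Hence $W_{k_1}(1),\dots,W_{k_m}(1)$ act deterministically on the identity. After merging the classes below $a$, and also those above $a$, the result is our initial configuration. So $\Pb[\widetilde X_n>y]$ is the probability that class $a$ ends at a position above $y-n$ under the sequence $W_{k_1}(1),\dots,W_{k_m}(1),\mathbf W$.

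By the color-position symmetry, this equals the probability that position $a$ ends with a class above $y-n$ under the reversed sequence. Mark the classes above $y-n$ by $1$ and the others by $0$. By the symmetry again, the marks on $[0,R]$ after the reversal of $\mathbf W$ have the law of $(\ind_{\{X_n(i)>y\}})_{0\le i\le R}$. By \eqref{eq:iid} they converge in law to $\xi$. On marks, $W_k(1)$ changes $01$ to $10$ surely, and changes $10$ to $01$ with probability $q$. Let $p(\xi)$ be the probability that $W_{k_m}(1),\dots,W_{k_1}(1)$, applied to $\xi$ in this order, leave a $1$ at position $a$. Then $\Pb[\widetilde X_n>un]\to\E[p(\xi)]$.

\medskip
\textbf{Step 2. Two martingales.} Fix the initial value of $\xi$. Each time we apply $W_{k_j}(1)$ to $\xi$, we also undo the $j$th exchange in the configuration $(\eta,X)$. In this step and the next, $\xi$, $\eta$, $X$ and $S$ denote the current values, while $S_*$ remains the initial minimum. Let $S'(z)=S(z)+\ind_{\{z<X\}}$. Its increments are $\xi-\eta'$, where $\eta'=\eta+\ind_{\{X\}}$. Call $z$ a \textbf{descent} of a path $P$ if $P(z)=P(z-1)-1$, and define
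\[
\cZ(P)=\frac{q^{P(-1)}}{1-q}+\sum_{z\text{ descent of }P}q^{P(z)}.
\]
We claim that $\cZ(S)$ and $\cZ(S')$ are martingales, and that $\min S$ never increases.

An update across $(k,k+1)$ can only change $S(k)$. The pair $(\eta(k),\eta(k+1))$ either has equal entries or changes from $01$ to $10$. There are three cases.
\begin{itemize}
\item The $\eta$-pair has equal entries. The two increments of $S$ are then permuted, and they do not have opposite signs.
\item The $\eta$-pair changes and the $\xi$-pair is $00$, $11$ or $01$. The increments change by $(0,-1)\to(-1,0)$, $(1,0)\to(0,1)$ or $(0,0)\to(0,0)$, respectively.
\item The $\eta$-pair changes and the $\xi$-pair is $10$. The increments $(1,-1)$ become $(0,0)$ with probability $1-q$ and $(-1,1)$ with probability $q$.
\end{itemize}
In the first two cases $\cZ(S)$ and $\min S$ are unchanged. In the third case the minimum cannot increase. There the term $q^{S(k-1)}$ is replaced by $q^{S(k-1)-1}$ with probability $q$ and by $0$ otherwise, which preserves its mean. The same three cases cover $\eta'$ and $S'$, so the claim follows.

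\medskip
\textbf{Step 3. The bounds.} With sums running over descents of $S$, we have at every stage
\begin{align*}
\cZ(S)-\cZ(S')&=q^{S(-1)}+(1-q)\sum_{z<X}q^{S(z)}-q^{S(X)}\ind_{\{\xi(X)=0\}},\\
\cZ(S')-q\cZ(S)&=q^{S(X)}\ind_{\{\xi(X)=0\}}+(1-q)\sum_{z>X}q^{S(z)}.
\end{align*}
Initially these are at most $q^{S_*}$ times the first and the second sum in \eqref{eq:pbounds}, respectively. At the end the configuration is sorted and $X=a$. Then $S$ is nonincreasing up to $a-1$ and nondecreasing afterwards. So the first sum above telescopes and the second is empty, and the two final values are
\[
q^{\min S}\ind_{\{\xi(a)=1\}}\qquad\text{and}\qquad q^{\min S}\ind_{\{\xi(a)=0\}}.
\]
By Step 2 we have $q^{\min S}\ge q^{S_*}$. The expectations of the final values are therefore at least $q^{S_*}p$ and $q^{S_*}(1-p)$. The martingale property now gives \eqref{eq:pbounds}.
\end{proof}

\appendix

\section{An exponential moment of the height function}\label{ap:moment}

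We prove \eqref{eq:low} with the Rains--EJS identity \cite{EJS}, in the six-vertex form found by Landon and Sosoe \cite{LS}. It suffices to consider $h=h(0,0;n,t)$. Put $v=n/t$. We always have $h\ge\max(0,t-n)$, so $\bar h\ge0$ when $v\notin\cI$. Assume from now on that $v\in\cI$.

Consider the single-class model in a box with $n$ columns and $t$ rows, with arbitrary incoming particles. Let $N_{\mathrm l},N_{\mathrm b},N_{\mathrm t},N_{\mathrm r}$ count the particles crossing its left, bottom, top and right sides, and put $H=N_{\mathrm l}-N_{\mathrm t}=N_{\mathrm r}-N_{\mathrm b}$. In the basic coupling, adding a particle on the left or removing one from the bottom cannot decrease $H$. A full left side and an empty bottom side give $H=h$, so $H\le h$ for all inputs.

The odds of an event of probability $w$ are $w/(1-w)$. Suppose that the two incoming edges of a vertex are occupied independently, with odds $e^\theta$ from below and $\kappa e^\theta$ from the left. Since $\kappa(1-b_2)=1-b_1$, the top and right edges then have this same law. So if all incoming edges of the box are independent with these odds, the top edges are independent with odds $e^\theta$.

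Let $\alpha>0$, and take independent inputs with odds $e^\theta$ on the bottom and $\kappa e^{\theta+\alpha}$ on the left. Weighting by $e^{-\alpha N_{\mathrm l}}$ changes the odds on the left to $\kappa e^\theta$. Hence
\[
\E[e^{-\alpha h}]\le\E[e^{-\alpha N_{\mathrm l}}e^{\alpha N_{\mathrm t}}]
=\Big(\frac{1+\kappa e^\theta}{1+\kappa e^{\theta+\alpha}}\Big)^t\Big(\frac{1+e^{\theta+\alpha}}{1+e^\theta}\Big)^n
=e^{t(\psi(\theta+\alpha)-\psi(\theta))},
\]
where $\psi(\theta)=v\log(1+e^\theta)-\log(1+\kappa e^\theta)$. Choose $e^\theta=\rho(v)/(1-\rho(v))$. Direct differentiation gives $\psi'(\theta)=-g(v)$ and $\psi''(\theta)=0$, and $|\psi'''|\le1+\kappa$ everywhere. Therefore $\E[e^{-\alpha\bar h}]\le e^{Ct\alpha^3}$. Markov's inequality with $\alpha=c\lambda^{1/2}t^{-1/3}$ gives \eqref{eq:low}.

\end{document}
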